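# Dimerization and the absence of Chubukov's quantum nematic phase in the spin-1 chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bilinear-biquadratic spin-1 chain is studied analytically between the ferromagnetic instability and the biquadratic point. Chubukov's gapped nondimerized phase is shown to exist nowhere in this interval. We also prove that the chain is dimerized and has a spin gap wherever its magnetic susceptibility is bounded. This bound is established for $-0.647\pi<\theta<-\pi/2$, so dimerization is unconditional there.

## I. Introduction

The isotropic spin-1 chain with nearest-neighbor couplings has the Hamiltonian

$$\sum_x\left[\cos\theta\;\mathbf S_x\cdot\mathbf S_{x+1}+\sin\theta\,(\mathbf S_x\cdot\mathbf S_{x+1})^2\right].\tag{1}$$

It is ferromagnetic up to $\theta_F=-3\pi/4$ and dimerized at the integrable point $\theta=-\pi/2$ [1,2]. The interval in between has been disputed for more than thirty years.

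Chubukov [3] proposed that next to $\theta_F$ there is a quantum nematic phase with a unique ground state and a gap. Fáth and Sólyom [4] found no sign of it numerically, but could not exclude a narrow nematic window. A critical nematic phase was later considered as well [5]. Subsequent numerical and field-theoretical work [6–9] favors dimerization all the way to $\theta_F$.

Much less has been proved. Aizenman, Duminil-Copin and Warzel [10] established dimerization at the single point $\theta=-\pi/2$. Away from that point it is known for the $O(n)$ generalization of Eq. (1) with $n$ large [11,12]. These results do not reach $n=3$, which is the spin-1 chain.

Our goal is to treat this chain for $\theta_F<\theta<-\pi/2$. Let $P$ exchange two neighboring spins, and let $Q$ be three times their singlet projector. Then $\mathbf S\cdot\mathbf S=P-Q$ and $(\mathbf S\cdot\mathbf S)^2=1+Q$. Up to a positive factor and a constant, Eq. (1) becomes

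$$H=-\sum_x\left[uP_{x,x+1}+(1-u)Q_{x,x+1}\right]-E_L,\qquad u=\cot\theta\in(0,1).\tag{2}$$

We work on rings of even length $L$ and choose $E_L$ so that the ground-state energy is zero. The *spin gap* $\Delta_L$ is the lowest energy with total spin $S_T\ge1$. We call the susceptibility *bounded* if there is a $\chi<\infty$ such that

$$H-\sum_x h_x\,(S^z_x+S^z_{x+1})\ \ge\ -\frac{\chi}{2}\sum_x h_x^2\tag{3}$$

for all large even $L$ and all real $h$. It is enough to have this for fields with $\max|h_x|$ below a fixed constant, since larger entries can be estimated in norm.

We prove three statements.

**(A)** Let $\theta_F<\theta<-\pi/2$ and suppose that $\Delta_L\ge\Delta>0$ along a sequence of rings. Then the chain is *dimerized*: there are a local operator $O$ and a $c>0$ such that, on all large rings of the sequence,

$$(-1)^x\,\mathrm{Re}\,\langle O_0O_x^\dagger\rangle\ge c\qquad\text{for all }x.\tag{4}$$

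In particular, Chubukov's phase exists nowhere in this interval.

**(B)** Let $\theta_F<\theta<-\pi/2$ and suppose that the susceptibility is bounded. Then $\liminf\Delta_L>0$, spin and quadrupole correlations decay exponentially, and the chain is dimerized.

**(C)** The susceptibility is bounded for $u<1/2$. The conclusions of (B) therefore hold unconditionally for $-\pi/2-\arctan\frac12<\theta<-\pi/2$.

The main work is in (B). We have not proved Eq. (3) for $u\ge1/2$, so closer to $\theta_F$ statement (B) is conditional.

The route to (B), from a stiffness that is monotone in the scale to a Peierls estimate, follows the recent proofs of exponential decay in the classical $O(n)$ model [13–15], most closely that of Li [15]. Ding, Huang and Yang [14] also use a third loop color to separate $n>2$ from $n=2$, and they count long loops by complex rotations. Those proofs use a positive measure on classical spins. Because of its Berry phases [7,8] we have no such measure for the quantum chain, and we use the positivity of its loop representation instead.

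Statement (A) is proved in Sec. II. Section III proves (C) and estimates long lines. Section IV shows that the spin stiffness vanishes, and Sec. V deduces (B). Constants $C,c$ do not depend on $L$. Lengths are rounded to integers where necessary.

## II. Study of the ground-state degeneracy

One signature of dimerization examined in Ref. [4] is a second singlet, with momentum $\pi$, that joins the ground state. We show that a spin gap forces this to happen.

We use the loop representation of Refs. [16–18]. Choose phases so that $Q=\sum_{m,m'}|m,-m\rangle\langle m',-m'|$ in the $S^z$ basis. Expanding $e^{-\beta H}$ places *links* on the bonds of the space-time torus: crosses ($P$) at rate $u$ and double bars ($Q$) at rate $1-u$. A world line that meets a link jumps to the neighboring site. It keeps its time direction at a cross and reverses it at a double bar. The lines close into loops, and a configuration has weight $3^{\#\text{loops}}$.

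Orient each loop $\ell$ arbitrarily. Given the links, the loops carry independent *colors* $\epsilon_\ell$, uniform in $\{0,\pm1\}$. The spin $S^z$ equals $\epsilon_\ell$ where $\ell$ runs upward and $-\epsilon_\ell$ where it runs downward.

For an interval $I$ put $S_I=\sum_{x\in I}S^z_x=\sum_\ell\epsilon_\ell w_\ell$, where $w_\ell$ counts the passages of $\ell$ through $I$ at time zero with signs. As in Ref. [17], the number $n$ of loops with odd $w_\ell$ has the parity of $|I|$. Averaging over colors gives $\langle e^{i\pi S_I}\rangle=\mathbb E(-1/3)^n$ and $\langle S_I^2\rangle\ge\frac23\mathbb E\,n$. By Jensen's inequality,

$$(-1)^{|I|}\langle e^{i\pi S_I}\rangle\ \ge\ 3^{-\frac32\langle S_I^2\rangle}.\tag{5}$$

Now assume $\Delta_L\ge\Delta$. The ground state is then a singlet, and by the Perron–Frobenius theorem it is unique and has momentum zero. The operator $S(g)=\sum_xg(x)S^z_x$ takes it to a triplet. Hence

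$$\langle S(g)^2\rangle\le\frac1{2\Delta}\big\langle[S(g),[H,S(g)]]\big\rangle\le\frac C\Delta\sum_x(\nabla g)^2.\tag{6}$$

So the right side of Eq. (5) is at least some $2c>0$, for every $I$.

Let $f_x$ jump from $0$ to $\pi$ across the bond $(x,x+1)$ and return linearly to $0$ over the next $R$ bonds. Put $O_x=e^{iS(f_x)}$, a local twist operator in the spirit of Ref. [19]. For $I=\{1,\dots,x\}$, the function $g=f_0-f_x-\pi1_I$ has $\sum(\nabla g)^2\le2\pi^2/R$. By Eq. (6), $\langle O_0O_x^\dagger\rangle$ differs from $\langle e^{i\pi S_I}\rangle$ by at most $C/\sqrt{\Delta R}$. A large fixed $R$ gives Eq. (4) and proves (A).

The trial state $\sum_x(-1)^xO_x^\dagger|0\rangle$ has momentum $\pi$ and squared norm at least $cL^2$. The usual double commutator bounds its energy by $C/L$, so there is a $k=\pi$ singlet this close to the ground state.

In an infinite-volume limit, the staggered average of $O_x$ is a nonzero central element that changes sign under translation. The limit state is therefore a mixture of two distinct ground states exchanged by translation. A unique gapped ground state of the infinite chain is excluded too, since it would satisfy Eqs. (5) and (6).

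## III. Study of the magnetic response and of long lines

*Proof of (C).* This is the Gaussian domination of Dyson, Lieb and Simon [20], in the reflection positive range identified in Ref. [18]. In the Cartesian basis $\bar{\mathbf S}=-\mathbf S$, and

$$uP+(1-u)Q=\sum_\alpha\Lambda^\alpha\otimes\Lambda^\alpha-\kappa\,\mathbf S\cdot\mathbf S,\qquad\kappa=\tfrac12-u>0,$$

where the $\Lambda^\alpha$ form an orthonormal basis of real symmetric matrices. Let $H(h)$ be $H$ with each $\kappa S^z_xS^z_{x+1}$ replaced by

$$\tfrac\kappa2\left[(S^z_x+S^z_{x+1}-h_x)^2-(S^z_x)^2-(S^z_{x+1})^2\right].$$

Cutting the ring at two opposite bonds puts it in the form $A\otimes1+1\otimes\bar B-\sum_iC_i\otimes\bar D_i$. The reflection inequality [20,21] says that the ground-state energy of such an operator is at least the mean of those obtained with $(B,D)=(A,C)$ and with $(A,C)=(B,D)$. These two operators are again of the form $H(h')$, with $h'=0$ on the cut bonds.

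Among the fields that minimize the energy, take one with the fewest nonzero entries. Cutting at a nonzero entry would produce a minimizer with fewer, so $h=0$ is a minimizer. Thus $H(h)\ge0$, which is Eq. (3) with $\chi=1/\kappa$.

From here on we assume only Eq. (3).

*Norms of events.* Let $g\ge0$ depend on the links in a time slab of height $T$. Let $\hat g$ be the expansion of $e^{-TH}$ weighted by $g$, and write $\|g\|$ for its operator norm.

This norm is monotone, subadditive, and submultiplicative over disjoint slabs. Also $\|1\|=1$, and Hölder's inequality gives $\|g^\vartheta\|\le\|g\|^\vartheta$ for $0\le\vartheta\le1$. It is the limit of $[\mathrm{Tr}(\hat g\hat g^{\mathsf T})^m]^{1/2m}$, and this trace is a loop integral with $g$ and its time reflection in alternate slabs. The expectation of a product over disjoint slabs is at most $3^L$ times the product of the norms. In the ground state the factor $3^L$ is absent.

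A *field* $a$ consists of a magnetic part $b_x=h_{x-1}+h_x$ and a twist $\nu_x$ with $|\nu_x|\le1$. Both may depend on time. For an oriented path put $a(\gamma)=\int_\gamma(b\,dt+\nu\,dx)$. Let $U(a)$ be the slab operator in which a line of color $\epsilon$ has the weight $e^{\epsilon a(\gamma)}$.

In the generator of $U(a)$, a matrix element that carries spin $\delta$ across bond $x$ is multiplied by $e^{\nu_x\delta}$. The Hermitian part has $\cosh\nu_x\delta$ instead, so Eq. (3) gives

$$\|U(a)\|\le\exp\Big[C\int dt\sum_x(h_x^2+\nu_x^2)\Big].\tag{7}$$

*Cutting lines.* A field does not detect two antiparallel pieces of one loop. To make them visible we cut the loops.

Divide a slab into subslabs of two kinds. A *field* subslab carries a field $a$. In a *cut* subslab $a=0$, and $N$ candidate points on the lines are chosen using only the links of that subslab. Suppose that, for some $\eta>0$,

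$$g\le\sum_{\mathcal C}\ \prod_{\gamma\in\mathcal C}\frac{\eta^2}{3}\,e^{|a(\gamma)|}.\tag{8}$$

Here each $\mathcal C$ is a collection of disjoint paths in the slab that join candidate points, and different collections have different sets of end points. Then

$$\|g\|\le\prod_{\rm field}\|U(a)\|\ \prod_{\rm cut}\big\|(1+3\eta)^N\big\|.\tag{9}$$

To see this, sum over all subsets of candidates in each cut subslab. At every chosen point insert $\eta$ times the $3\times3$ matrix with all entries $1$. Let $\mathcal A$ be the ordered product of the resulting operators and the $U(a)$.

In $\mathrm{Tr}(\mathcal A\mathcal A^{\mathsf T})^m$ the cuts break the loops into pieces $\gamma$, each of weight $1+2\cosh a(\gamma)\ge\max(3,e^{|a(\gamma)|})$. There are at least as many pieces as loops, so Eq. (8) gives $\|g\|\le\|\mathcal A\|$. Each cut adds at most one piece, so the same trace comparison bounds the operator of a cut subslab by $\|(1+3\eta)^N\|$. This proves Eq. (9).

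*Vertical lines.* A *crossing* of a slab is a piece of line in its interior that joins the bottom to the top. For any set $J$ of sites, let $N(T,J)$ count the crossings of a slab of height $T$ that stay in $J$. We claim that for every $\lambda>1$,

$$\big\|\lambda^{N(T,J)}\big\|\le e^{C_\lambda|J|/T}.\tag{10}$$

For $T\le1$ this follows from $N\le|J|$. Write $\phi(T)$ for the logarithm of the left side, and divide a slab of height $3T$ into thirds. In each outer third, put one candidate on every crossing that stays in $J$. In the middle third, put $h=b/2$ on all bonds touching $J$.

Choose $1+3\eta=\lambda^{1/12}$ and $\eta^2e^{bT}=3\lambda$. Expanding $\lambda^{N(3T,J)}$ over subsets of the crossings gives Eq. (8). Hence $\phi(3T)\le\frac16\phi(T)+C'_\lambda|J|/T$, and Eq. (10) follows by induction.

*Horizontal lines.* A path *traverses* a spatial interval if it joins its two ends. Let $p(d,T)$ be the least number with the following property, for all large $L$: for any $k$ disjoint intervals of length $d$, the event that each is traversed within a given slab of height $T$ has norm at most $p^k$.

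Divide the slab into $120$ equal subslabs and each interval into thirds. Take a traversing path that stays in its interval, and in it an initial piece traversing the left third and a final piece traversing the right third. Call the interval *flat* if one of these pieces lies within four consecutive subslabs, and *steep* otherwise.

In a steep interval each of the two pieces crosses at least two subslabs. Moreover, in some subslab $i$ the path makes a net displacement of at least $d/360$ inside the middle third.

Consider $k$ steep intervals with the same $i$. Put a constant twist $\nu$ on their middle thirds in subslab $i$. Make all other subslabs cut subslabs, with candidates on the crossings that stay in the outer thirds. Taking $\eta=\frac13\min(1,T/d)$ in Eqs. (9) and (10) bounds the norm of this event by

$$\left[C(1+d/T)^2\,e^{-\nu d/360}\right]^k\,\|U(\nu)\|.\tag{11}$$

Let $q\le1$ be the least number such that this event always has norm at most $q^k$.

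Each interval has at most $360$ types, given by $i$ or by the side and position of a flat piece. If half of the intervals are steep, at least $k/240$ of them share the same $i$. Otherwise at least $k/8$ have their flat pieces in one family of mutually disjoint groups of four subslabs. Summing over types gives

$$p(d,T)\le360\max\left\{q^{1/240},\ p(d/3,T/30)^{1/8}\right\}.\tag{12}$$

With $\nu=c/T$, Eqs. (7) and (11) give $q\le Ce^{-cd/T}$.

For $1\le T\le30$ we also have $p\le e^{-cd}$. Indeed, every bond of a traversed interval carries a link. Adding a link changes the number of loops by at most one, so the links are stochastically dominated by a Poisson process of rate $3$ [22].

In Eq. (12) the ratio $d/T$ is multiplied by $10$, while the exponent is divided only by $8$. Induction on $T$ therefore gives

$$p(d,T)\le Ce^{-cd/T}\qquad(T\ge1).\tag{13}$$

## IV. Search for soft modes

A critical nematic phase would have a linearly dispersing spin mode and a nonzero spin stiffness. We now show that under Eq. (3) the stiffness vanishes. Several ground states might coexist, so we treat all of them.

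Let $\mathcal K$ be the compact convex set of states of the infinite chain that are invariant under translations and $z$ rotations and have the minimal energy per site $e$. They are ground states [23]. For $\omega\in\mathcal K$, let $\Omega$ be the GNS vector and $H\ge0$ the Hamiltonian. Let $\mathcal H_0$ be the subspace generated from $\Omega$ by local operators conserving $S^z$, and let $\rho$ be the law of the configuration $s=(S^z_x)$.

*The law $\rho$ determines $\omega$, and $\mathcal H_0=L^2(\rho)$.* On $n$ consecutive sites write $\Omega=\sum_s\sqrt{\rho(s)}\,|s\rangle\otimes v_s$ with unit vectors $v_s$. Call $s\to s'$ a *move* if it is an off-diagonal entry of one bond term.

Every state of the $n$ sites has energy at least $ne-C$. Comparing $\omega$ with $\sum_s\sqrt{\rho(s)}\,|s\rangle$ shows that the latter has energy at most $ne+C$, and that

$$\sum_{\rm moves}\sqrt{\rho(s)\rho(s')}\,\|v_s-v_{s'}\|^2\le C.\tag{14}$$

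Fix a type of move and a small $\eta$. Let $\varepsilon_x$ be the probability that this move applies at bond $x$ and has $\rho(s')<\eta^2\rho(s)$. At every third bond, independently with probability $16\eta^2$, interchange the two bond configurations that it connects.

For any move at any bond, $\sum_s\sqrt{\rho(s)\rho(s')}$ is concave and homogeneous in $\rho$. Interchanges away from that bond therefore do not lower it, and the one interchange that can overlap the bond lowers it by $O(\eta^2)$ at most. For the chosen move at a treated bond there is also a gain of $2\eta\varepsilon_x$. The diagonal energy changes by $O(\eta^2)$ per bond. Since the new energy is at least $ne-C$,

$$n^{-1}\sum_x\varepsilon_x\le C\eta+C/(\eta n).$$

Thus, for a uniformly chosen bond, the ratio $\rho(s)/\rho(s')$ is tight as $n\to\infty$. By Eq. (14), $\|v_s-v_{s'}\|\to0$ in probability. Both properties pass to any fixed sequence of moves, and moves connect all configurations of an interval with the same magnetization.

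A local matrix unit conserving $S^z$ therefore maps $\Omega$, up to a vanishing error, to $\sum\sqrt{\rho(s)}\,|s'\rangle\otimes v_{s'}$. This is a diagonal function, determined by $\rho$, applied to $\Omega$. The claim follows.

*The loop measure.* Each $\omega\in\mathcal K$ has a measure $\mu$ on colored loop configurations of $\mathbb Z\times\mathbb R$ that is invariant under translations and time reflection and has three properties.

1. The spins form a Markov process with semigroup $e^{-tH}$, also with respect to the full past including the links.
2. The measure is invariant under recoloring a finite loop.
3. Let $\mathcal E$ depend on the links in a rectangle. If any $k$ disjoint horizontal translates of $\mathcal E$ have joint norm at most $p^k$, then $\mu(\mathcal E)\le p$.

To construct it, take the torus measures of $H-\lambda\sum_xV_x$ with $V$ local and diagonal. Let $\beta\to\infty$, then $L\to\infty$, then $\lambda\to0$. Subsequential local limits exist because the entropy density relative to the Poisson process is bounded. Form the closed convex hull of these limits.

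By the variational principle, the limit obtained from $V$ has $\langle V\rangle\ge\omega(V)$. By the Hahn–Banach theorem, some $\mu$ in the hull has spin law $\rho$. Its quantum state is $\omega$, by the previous claim.

Property 2 holds because recoloring a given loop changes the weight by $e^{O(\lambda)}$. For property 3, tile the torus by $k$ rectangles. At $\lambda=0$ the mean of $\prod(1+y1_{\mathcal E})$ is at most $3^L(1+yp)^k$. The perturbation changes densities by $e^{O(\lambda\beta L)}$. Jensen's inequality gives $\mu(\mathcal E)\ln(1+y)\le\ln(1+yp)$, and we let $y\to0$.

For property 1, the multi-time correlations are bounded analytic functions whose real-time boundary values converge. They are therefore generated by $e^{-tH}$. Positivity under the time reflection $\Theta$ survives limits and mixtures. For a function $G$ of future spins it gives $\|\mathbb E[G|\text{past}]\|_2^2\le\mathbb E[G\,\Theta G]$. Since $\mathcal H_0=L^2(\rho)$, the right side equals $\|\mathbb E[G|s(0)]\|_2^2$. The two conditional expectations must coincide.

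Property 3 and Eqs. (10) and (13) give, for intervals $J$ and $T\ge1$,

$$\mu\big(N(T,J)\ge k\big)\le e^{C|J|/T-k},\qquad\mu\big(J\text{ is traversed in a slab of height }T\big)\le Ce^{-c|J|/T}.\tag{15}$$

*Large loops are rare.* We next show that

$$\alpha(A):=\sup_{\tau\ge1}\ \mu\left(\text{some loop meets }[-\tau,\tau]^2\text{ and leaves }[-A\tau,A\tau]^2\right)\ \longrightarrow\ 0\tag{16}$$

as $A\to\infty$. The argument adapts the complex rotation of Ref. [24].

Take $B\gg K\ge3$, $T=B\tau$ and $A\ge KB$. By Eq. (15), outside an event of probability $Ce^{-cK}$ such a loop does two things in succession. It crosses a slab $\tau\le\pm t\le3\tau$ within $|x|\le K\tau$. Then it crosses a slab $T\le\pm t\le2T$ within $|x|\le KT$.

Let $f$ equal $f_0=\sqrt{\ln(B/K)}$ for $|x|,|t|\le K\tau$, vanish outside $|x|,|t|\le T$, and interpolate logarithmically. Its Dirichlet integral is bounded, and we may take it of the form $g_x+g_{x-1}$.

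Split $df=a_1+a_2$, where $a_2$ is the part in $\tau\le|t|\le2\tau$. Then $a_1$ vanishes on these slabs, and $a_2$ vanishes on $2\tau\le|t|\le3\tau$. Along the path between the two crossings, one of the two fields has $|a_i(\gamma)|\ge f_0/2$.

Apply Eq. (9) with $\eta=1$, cutting in the inner slabs where $a_i$ vanishes and in the two outer slabs. The candidates are the crossings confined as above. Equations (7) and (10) and property 3 give

$$\alpha(A)\le Ce^{-cK}+Ce^{CK-f_0/2}.$$

Letting $B\to\infty$ and then $K\to\infty$ proves Eq. (16). In particular all loops are finite, so their colors are independent and uniform given the links.

*The stiffness.* Fix a smooth $f_*$ supported in $[-1,1]$ with $\int f_*'^2=1$, and put

$$f(x)=Rf_*(x/R),\qquad X=S(f),$$

$$j=i[H,X]=\sum_x\nabla f(x)\,j_x,\qquad k=[X,[H,X]]=\sum_x(\nabla f(x))^2k_x.$$

Let $m(dE)$ be $2E$ times the spectral measure of $X\Omega$. Then $\int m=\omega(k)\le CR$ and $\int E^2m=\omega([j,[H,j]])\le CR$. Put

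$$m_\tau=\int\frac{m(dE)}{1+\tau^2E^2}=\int_0^\infty\frac{dt}{\tau}\,e^{-t/\tau}\int m(dE)\cos Et.$$

The inner integral equals $\sum_{x,y}\nabla f(x)\nabla f(y)\,c_t(x-y)$. Here $c_t$ is the even part of $\omega(k_0)\delta_{x0}-i\int_0^t\omega([j_x(t'),j_0])\,dt'$, with real-time evolution.

This quadratic form is at most $C\sum(\nabla f)^2$ in modulus for every finitely supported $f$, so $|\hat c_t(q)|\le C$. By the Lieb–Robinson bound [25], $c_t(x)$ decays exponentially for $|x|>C(1+t)$. Bernstein's inequality for trigonometric polynomials then gives $|\hat c_t(q)-\hat c_t(0)|\le C(1+t)^2q^2$. Therefore, for $\tau\ge1$,

$$\left|\frac{m_\tau}{R}-\Upsilon_\tau\right|\le\frac{C\tau^2}{R^2}+\frac CR,\qquad\Upsilon_\tau=\int_0^\infty\frac{dt}\tau\,e^{-t/\tau}\,\hat c_t(0).\tag{17}$$

The function $\Upsilon_\tau(\omega)$ is nonnegative and decreasing in $\tau$, and it is affine and continuous in $\omega$. Its limit $\Upsilon$ is the spin stiffness.

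We show that $\Upsilon=0$ on $\mathcal K$. An affine upper semicontinuous function attains its maximum at an extreme point. So we may assume that $\omega$ is ergodic, and spatial averages of quasilocal operators, applied to $\Omega$, converge to multiples of $\Omega$.

*Marked loops.* Put $R=A\tau$. Write $X(t)=\sum_\ell\epsilon_\ell X_\ell(t)$ for the process in imaginary time, and let

$$Y=X(2\tau)-2X(\tau)+X(0)=\sum_\ell\epsilon_\ell Y_\ell.$$

The Hermitian part of $e^{\lambda X}He^{-\lambda X}$ is at least $-C\lambda^2R$ for small $\lambda$. Hence $\|X(t)-X(0)\|_4\le C\sqrt{tR}$ for $t\ge1$.

Mark every crossing of the slab $[-2\tau,-\tau]$ whose lower end lies in $[-2R,2R]$. Let $n_\ell$ be the number of marks on $\ell$, and put

$$F=A^{-1}\sum_\ell n_\ell\left(\epsilon_\ell^2-\tfrac23\right).$$

As a sum over the marks, $F$ depends only on times up to $-\tau$. Averaging over colors gives $\mathbb EF=0$ and

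$$\mathbb E[FY^2]=\frac2{9A}\,\mathbb E\sum_\ell n_\ell Y_\ell^2,\qquad\mathbb EF^2=\frac2{9A^2}\,\mathbb E\sum_\ell n_\ell^2.\tag{18}$$

This is the step that needs the color $0$. For spin $1/2$ the corresponding $F$ would vanish identically.

By Eq. (15), the number of marks starting in a cell of width $\tau$ has uniform exponential tails. So $\|F\|_8\le C$. Equation (16) and the Schwarz inequality give

$$\mathbb EF^2\le CA^{-2}\sum_{i,i'}\alpha(c|i-i'|)^{1/2},$$

where the sum runs over the $4A$ cells. Consequently $\varepsilon(A):=\sup_\tau\|F\|_4\to0$ as $A\to\infty$.

We estimate $\mathbb E[FY^2]$ by a martingale approximation of Kipnis–Varadhan type [26]. Fix an integer $\sigma\ge2$ and $A$, and let $\tau\to\infty$ along the factorials. Put $\xi_r=X((r+1)\sigma)-X(r\sigma)$, and let $\zeta_r$ be its conditional mean given the past of time $r\sigma$.

Then $Y=\sum_r\psi_r\xi_r$, with $2\tau/\sigma$ signs $\psi_r$ that sum to zero. Write $Y=M+Z$ with $Z=\sum_r\psi_r\zeta_r$. Since $M$ is a sum of martingale differences,

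$$\mathbb E[FM^2]=\sum_r\mathbb E[F\xi_r^2]-\sum_r\mathbb E[F\zeta_r^2].\tag{19}$$

*The terms $\mathbb E[F\xi_r^2]$ are $o(R)$, uniformly in $r$.* They equal $\langle\Phi,e^{-(\tau+r\sigma)H}\Psi\rangle$, where $\Phi=\mathbb E[F|s(-\tau)]$ is orthogonal to $\Omega$ and

$$\Psi=[X,[X,e^{-\sigma H}]]\,\Omega=\int_0^\sigma dt\,e^{-tH}\big[k-2j\,g(H)\,j\big]\Omega,\qquad g(E)=\frac{1-e^{-(\sigma-t)E}}E.$$

We have $\|\Psi\|\le\|\xi_0\|_4^2\le C\sigma R$. Fix a small $\eta>0$. Because of the factor $e^{-\tau H}$, only the projection $\Pi$ onto energies below $\eta/2$ contributes in the limit. By ergodicity, $k\Omega/R$ tends to a multiple of $\Omega$.

Split $g=g_1+g_2$ with a smooth cutoff, so that $g_1$ is supported in $[\eta/2,2/\eta]$ and equals $g$ on $[\eta,1/\eta]$. Then $g_1(H)j\Omega=j^+\Omega$, where $j^+$ is a real-time average of $j$ that raises the energy by at least $\eta/2$.

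Thus $\Pi j^+=0$, and $\Pi jj^+\Omega=\Pi[j,j^+]\Omega$. By the Lieb–Robinson bound, $[j,j^+]/R$ is asymptotically a spatial average of a quasilocal operator. This term also tends to a multiple of $\Omega$.

For $g_2$, the two moment bounds on $m$ give $\|(1+H)^{1/2}g_2(H)j\Omega\|^2\le C_\sigma\eta R$. Expanding $e^{i\lambda X}He^{-i\lambda X}\ge0$ at $\lambda=\pm R^{-1/2}$ gives $\pm j\le C\sqrt R\,(1+H)$. So $\|\Pi jg_2(H)j\Omega\|\le C_\sigma\sqrt\eta\,R$.

The same bounds justify dominated convergence in $t$. Since $\eta$ is arbitrary, the claim follows.

*The drift terms are small.* As a vector, $\zeta_r=(e^{-\sigma H}-1)X\Omega$. Hence

$$\|Z\|_2^2=\int\frac{m(dE)}{2E}(1-e^{-\sigma E})^2\sum_{r,r'}\psi_r\psi_{r'}e^{-|r-r'|\sigma E}\le4\tau\int m(dE)\,\min\Big(\tau^2E^2,\,1,\,\frac1{\sigma E}\Big).$$

The first entry of the minimum uses $\sum\psi_r=0$, and the others follow by summing a geometric series.

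Put $\delta_\sigma=\Upsilon_{\sqrt\sigma}-\Upsilon+\sigma^{-1/2}$, which tends to zero as $\sigma\to\infty$. Splitting the integral at $E=\sigma^{-1/2}$ and using Eq. (17), we obtain

$$\|Z\|_2^2\le C\tau\left(m_{\sqrt\sigma}-m_\tau+R\sigma^{-1/2}\right)\le C\tau R\left(A^{-2}+\delta_\sigma+o(1)\right).$$

Similarly, splitting at $\sigma^{-3/2}$ and $\sigma^{-1/2}$,

$$\|\zeta_r\|_2^2\le\sigma\int m(dE)\min\Big(\sigma E,\frac1{\sigma E}\Big)\le C\sigma R\,\big(\delta_\sigma+o(1)\big).$$

Also $\|\zeta_r\|_4\le C\sqrt{\sigma R}$, and Burkholder's inequality gives $\|M\|_4\le C\sqrt{\tau R}$. Apply Hölder's inequality to Eq. (19) and to $Y^2-M^2=Z(Y+M)$. The result is

$$|\mathbb E[FY^2]|\le C\varepsilon(A)\,\tau R\,\big(A^{-1}+\delta_\sigma^{1/2}\big)+o(\tau R).$$

Letting $\sigma\to\infty$ and using Eq. (18),

$$\limsup_\tau\ \frac1{\tau R}\,\mathbb E\sum_\ell n_\ell Y_\ell^2\le C\varepsilon(A).\tag{20}$$

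*The stiffness vanishes.* Call a loop *tall* if its extent in time exceeds $6\tau$. A tall loop with $Y_\ell\ne0$ reaches time $-2\tau$ or $4\tau$. It therefore carries a mark, or the mirror image of one in the slab $[3\tau,4\tau]$, unless $[R,2R]$ or $[-2R,-R]$ is traversed between these times.

The exception has probability $Ce^{-cA}$. Moreover $\sum_\ell Y_\ell^2=\frac32\mathbb E[Y^2|\text{links}]$ has $L^2$ norm at most $C\tau R$. By Eq. (20) and time reflection,

$$\mathbb E\sum_{\rm tall}Y_\ell^2\le\big(\varepsilon'(A)+o(1)\big)\,\tau R,\qquad\varepsilon'(A)\to0.$$

Now let $Y^{(K)}$ be the second difference of $X$ with step $K\tau$. It is a combination of time translates of $Y$ with positive coefficients that sum to $K^2$. So tall loops contribute at most $K^4(\varepsilon'(A)+o(1))\tau R$ to its variance.

For any other loop, $X_\ell(t)\neq0$ implies $X_\ell(t+7\tau)=0$. These loops contribute at most $C\,\mathbb E(X(7\tau)-X(0))^2\le C\tau R$, independently of $K$. On the other hand,

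$$\mathbb E\big(Y^{(K)}\big)^2=\int m(dE)\,\frac{(1-e^{-K\tau E})(3-e^{-K\tau E})}{E}\ \ge\ K\tau\,m_{K\tau}.$$

With Eq. (17) this gives

$$\Upsilon\le C/K+K^3\varepsilon'(A)+CK^2/A^2.$$

Letting $A\to\infty$ and then $K\to\infty$ proves $\Upsilon=0$.

## V. Study of the spin gap

We turn the vanishing of the stiffness into an improvement of Eq. (7). Fix $\delta>0$. By Dini's theorem there is a $\tau$ with $\Upsilon_\tau\le\delta$ on all of $\mathcal K$. Using real-time evolution, define

$$B_x=i[H,B_x'],\qquad B'_x=\frac\tau2\int e^{-|t|/\tau}j_x(t)\,dt,$$

$$\tilde k_x=k_x-2i\Big[B_x,\sum_yj_y\Big]-\Big[B_x,\Big[\sum_yB_y,H\Big]\Big].$$

For $B=\sum_x\nabla f(x)B_x$ we have $B\Omega=iH(H^2+\tau^{-2})^{-1}j\Omega$. Hence

$$\omega\big(k-2i[B,j]-[B,[B,H]]\big)=\int\frac{m(dE)}{(1+\tau^2E^2)^2}\le m_\tau.$$

Dividing by $R$ and letting $R\to\infty$ gives $\omega(\tilde k_x)\le\delta$.

The operator $B'_x$ has exponentially small tails. We truncate it to a local Hermitian operator conserving $S^z$, so that $\omega(B_x)=0$ and $\omega(\tilde k_x)\le2\delta$ for every $\omega\in\mathcal K$.

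Let $O$ be any of $\tilde k$, $B$ and $-B$. There are $\lambda_0>0$ and $L_0$ such that, on every ring,

$$H-\lambda\sum_{x\in J}O_x\ \ge\ -3\delta\lambda|J|\qquad(0\le\lambda\le\lambda_0)\tag{21}$$

whenever $J$ is a union of intervals of length at least $L_0$.

Since $H\ge0$, it suffices to prove this at $\lambda=\lambda_0$. If it failed as $\lambda_0\to0$ and $L_0\to\infty$, there would be states with $\langle H\rangle=o(|J|)$ in which the mean of $O_x$ over $J$ exceeds $3\delta$. Replacing the state on each interval by the ground state of that interval cannot make $\langle H\rangle$ negative. So the mean bond energy in $J$ tends to $e$. Averaging over $x\in J$ and over $z$ rotations would give an $\omega\in\mathcal K$ with $\omega(O)\ge3\delta$, a contradiction.

Now fix $\Lambda$, and let $J$ be a union of intervals of length at least $T/\Lambda$. We claim that a constant twist $|\nu|\le\Lambda/T$ on $J$, in a slab of height $T$, satisfies

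$$\ln\|U(\nu)\|\le o(1)\,|J|/T\qquad(T\to\infty),\tag{22}$$

uniformly in $J$ and $L$.

First take a twist $\nu(t)$ that is switched on and off linearly in end layers of thickness $\eta T$. With a suitable sign convention for $\nu$, its generator is $H+\sum_J(i\nu j_x-\frac12\nu^2k_x)$ up to third order. Conjugating the evolution by $\exp[\nu(t)\sum_JB_x]$ leaves the slab operator unchanged. The terms proportional to $\nu$ are anti-Hermitian, so the Hermitian part of the new generator is

$$H-\tfrac12\nu^2\sum_J\tilde k_x\pm\dot\nu\sum_JB_x+O(|J|/T^3).$$

Apply Eq. (21) to each of the two sums, using half of $H$ for each. The logarithm of the norm is at most $[C\delta(\Lambda+\Lambda^2)+o(1)]\,|J|/T$.

A constant twist is this twist plus a remainder in the end layers. The Schwarz inequality gives $\|U(a_1+a_2)\|^2\le\|U(2a_1)\|\,\|U(2a_2)\|$. By Eq. (7) the remainder costs at most $C\eta\Lambda^2|J|/T$. Since $\delta$ and $\eta$ are arbitrary, Eq. (22) follows.

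Insert Eq. (22) into Eq. (11), with $d=\kappa T$ and $\nu=\Lambda/T$. As $\Lambda$ is arbitrary, $q\to0$ for every fixed $\kappa>0$. By Eq. (12), the quantity $\bar p(\kappa)=\limsup_Tp(\kappa T,T)$ satisfies $\bar p(\kappa)\le360\,\bar p(10\kappa)^{1/8}$. Iterating $n$ times and using Eq. (13),

$$\bar p(\kappa)\le360^{8/7}\left(Ce^{-c10^n\kappa}\right)^{8^{-n}}\longrightarrow0.\tag{23}$$

It remains to run a Peierls argument. Choose $\lambda$ large, then $\kappa$ with $6\kappa C_\lambda\le1$, and then $T$ large. Tile the torus by blocks of height $T$ and of widths between $\kappa T$ and $2\kappa T$. Take the numbers of rows and columns divisible by three.

Call a block *bad* if some loop meets it and leaves its $3\times3$ neighborhood. There are then four alternatives. The row above or the row below is crossed within the three columns, or the column to the left or to the right is traversed within the three rows. Each of the first two costs a factor $e/\lambda$ in norm, by Eq. (10). Each of the last two costs $p(\kappa T,3T)$, which is small by Eq. (23).

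Among any $n$ blocks, at least $n/9$ have disjoint, aligned neighborhoods. If these are all bad, a quarter of them share one alternative. So the total weight of configurations in which $n$ given blocks are bad is at most $3^L\varepsilon^n$. Here $\varepsilon$ can be made as small as we wish, independently of $L$ and $\beta$.

A configuration with nonzero magnetization contains a loop that winds around the time direction. Such a loop passes through a chain of $\beta/T$ distinct bad blocks. There are at most $L\,8^{\beta/T}$ chains. With $8\varepsilon\le1/e$,

$$\mathrm{Tr}_{S^z\ne0}\,e^{-\beta H}\le3^LL\,e^{-\beta/T}.$$

Letting $\beta\to\infty$ gives $\Delta_L\ge1/T$ for all large even $L$.

In the ground state, the same count shows that two points lie on one loop with a probability that decays exponentially in their distance. This probability bounds both $|\langle S^z_xS^z_y\rangle|$ and the connected correlation of $(S^z_x)^2$ and $(S^z_y)^2$. Together with (A), this proves (B).

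## VI. Conclusions

Throughout $-3\pi/4<\theta<-\pi/2$, a spin gap forces period doubling. The gapped nondimerized phase proposed by Chubukov therefore does not exist, even in the narrow window left open in Ref. [4].

In the same interval, a bounded susceptibility in the sense of Eq. (3) forces a spin gap. The chain is thus dimerized unless its susceptibility is unbounded, which excludes a critical nematic phase with a finite magnetic response. For $-0.647\pi<\theta<-\pi/2$ we have proved the bound, and dimerization and the spin gap hold without any assumption.

Closer to $\theta_F$, Eq. (3) remains unproved, because spatial reflection positivity fails for $u>1/2$. It is the only missing step in a proof of the direct transition found numerically in Ref. [4]. Our argument also gives no numerical value for the spin gap and does not control singlet excitations. It detects period doubling through the local operator of Sec. II rather than through the bond energy.

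## References

[1] M. N. Barber and M. T. Batchelor, Phys. Rev. B **40**, 4621 (1989).

[2] A. Klümper, Europhys. Lett. **9**, 815 (1989).

[3] A. V. Chubukov, Phys. Rev. B **43**, 3337 (1991).

[4] G. Fáth and J. Sólyom, Phys. Rev. B **51**, 3620 (1995); cond-mat/9501108.

[5] A. Läuchli, G. Schmid and S. Trebst, cond-mat/0311082; Phys. Rev. B **74**, 144426 (2006).

[6] K. Buchta, G. Fáth, Ö. Legeza and J. Sólyom, Phys. Rev. B **72**, 054433 (2005); M. Rizzi *et al.*, Phys. Rev. Lett. **95**, 240404 (2005).

[7] T. Grover and T. Senthil, Phys. Rev. Lett. **98**, 247202 (2007).

[8] S. Hu, A. M. Turner, K. Penc and F. Pollmann, Phys. Rev. Lett. **113**, 027202 (2014).

[9] Y.-W. Dai *et al.*, arXiv:2201.01434.

[10] M. Aizenman, H. Duminil-Copin and S. Warzel, Ann. Henri Poincaré **21**, 2737 (2020).

[11] J. E. Björnberg, P. Mühlbacher, B. Nachtergaele and D. Ueltschi, Commun. Math. Phys. **387**, 1151 (2021).

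[12] J. E. Björnberg and K. Ryan, arXiv:2506.06103.

[13] OpenAI, *Exponential decay in two-dimensional classical O(n) models*, preprint (2026).

[14] J. Ding, F. Huang and P. Yang, arXiv:2611.04908.

[15] R. Li, arXiv:2612.44513.

[16] B. Tóth, Lett. Math. Phys. **28**, 75 (1993).

[17] M. Aizenman and B. Nachtergaele, Commun. Math. Phys. **164**, 17 (1994).

[18] D. Ueltschi, J. Math. Phys. **54**, 083301 (2013).

[19] H. Tasaki, J. Stat. Phys. **170**, 653 (2018).

[20] F. J. Dyson, E. H. Lieb and B. Simon, J. Stat. Phys. **18**, 335 (1978).

[21] J. Fröhlich, R. Israel, E. H. Lieb and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[22] H.-O. Georgii and T. Küneth, J. Appl. Probab. **34**, 868 (1997).

[23] O. Bratteli, A. Kishimoto and D. W. Robinson, Commun. Math. Phys. **64**, 41 (1978).

[24] O. A. McBryan and T. Spencer, Commun. Math. Phys. **53**, 299 (1977).

[25] E. H. Lieb and D. W. Robinson, Commun. Math. Phys. **28**, 251 (1972).

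[26] C. Kipnis and S. R. S. Varadhan, Commun. Math. Phys. **104**, 1 (1986).
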